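\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\title{$2\times2$ hyperbolic systems of conservation laws\\
with data of bounded $p$-variation: the sharp range $p<3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct global entropy solutions of strictly hyperbolic $2\times2$ systems
of conservation laws for initial data of small $p$-variation, for every
$p\in[1,3)$ and with no assumption on the characteristic fields. The weak
$p$-variation is always propagated. When $r_i\cdot\nabla\lambda_i\ge0$, so is
the $p$-variation itself; this extends a theorem of Glass, which requires
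$p\le\frac32$. Both statements are false for every $p\ge3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Glimm's theorem \cite{Glimm} provides global entropy solutions of hyperbolic
systems of conservation laws for data of small total variation. For systems of
two equations the two wave families are weakly coupled, and rougher data are
possible. Glass \cite{Glass} showed that, for monotone characteristic fields,
one may use the $p$-variation with $p\le\frac32$. Here we determine the exact
range of exponents, and we remove the monotonicity assumption from the
existence theory.

We study
\begin{equation}\label{SCL}
u_t+f(u)_x=0\quad\text{in }\R_+\times\R,\qquad u(0,\cdot)=u_0,
\end{equation}
where $f:\Omega\subset\R^2\to\R^2$ is smooth and $Df$ has real eigenvalues
$\lambda_1<\lambda_2$, with eigenvectors $r_1,r_2$. Following \cite{Glass}, the
fields are called \emph{monotone} if, for a suitable orientation of $r_1,r_2$,
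\begin{equation}\label{M}\tag{\textbf{M}}
r_i\cdot\nabla\lambda_i\ge0\quad\text{in }\Omega,\qquad i=1,2.
\end{equation}
The $p$-variation and the \emph{weak $p$-variation} of a function $v$, defined
on a totally ordered set and with values in a normed space, are
\[
V_p(v)=\sup\Big(\sum_{k=1}^K|v(x_k)-v(x_{k-1})|^p\Big)^{1/p},\qquad
V_{p,\infty}(v)=\sup\,K^{\frac1p-1}\sum_{k=1}^K|v(x_k)-v(x_{k-1})|,
\]
the suprema being over all $K\geq1$ and $x_0<\dots<x_K$. One has
$V_{p,\infty}\le V_p$, and $V_q\le C_qV_{p,\infty}$ for $q>p$. We write
$\mathcal W_p$ for the space of functions on $\R$ with finite $p$-variation.
Near a state $\overline u\in\Omega$ we measure $u$ in Riemann coordinates
$(w_1,w_2)$, setting $V(u)^p=V(w_1)^p+V(w_2)^p$ for $V=V_p$ or $V_{p,\infty}$.

\begin{definition}
An \emph{entropy solution} of \eqref{SCL} is a bounded weak solution with values
in $\Omega$, continuous in time with values in $L^1_{loc}$, such that
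$\eta(u)_t+\zeta(u)_x\le0$ in distributions for every smooth pair $(\eta,\zeta)$
with $D\zeta=D\eta\,Df$ and $\eta$ convex.
\end{definition}

\begin{theorem}\label{T1}
Assume \eqref{M}. Let $p\in[1,3)$ and $\overline u\in\Omega$. There are
$\varepsilon_0,C>0$ such that, if
$\|u_0-\overline u\|_\infty+V_p(u_0)<\varepsilon_0$, then \eqref{SCL} has a
global entropy solution satisfying, for all $s,t\ge0$,
\[
V_p(u(t,\cdot))\le V_p(u_0)+CV_p(u_0)^3,\qquad
\int_\R|u(t,x)-u(s,x)|^p\,dx\le CV_p(u_0)^p\,|t-s|.
\]
\end{theorem}

\begin{theorem}\label{T2}
Consider any strictly hyperbolic $2\times2$ system. Let $p\in[1,3)$ and
$\overline u\in\Omega$. There are $\varepsilon_0,C>0$ such that, if
$\|u_0-\overline u\|_\infty+V_{p,\infty}(u_0)<\varepsilon_0$, then \eqref{SCL}
has a global entropy solution satisfying, for all $s,t\ge0$ and $q>p$,
\[
V_{p,\infty}(u(t,\cdot))\le V_{p,\infty}(u_0)+CV_{p,\infty}(u_0)^3,\qquad
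\int_\R|u(t,x)-u(s,x)|^q\,dx\le C_qV_{p,\infty}(u_0)^q\,|t-s|.
\]
\end{theorem}

\begin{theorem}\label{T3}
There is a strictly hyperbolic $2\times2$ system on a disc centered at $0$,
satisfying \eqref{M}, with the following property. For all $\varepsilon,T>0$
there is $u_0$ with $\|u_0\|_\infty+V_3(u_0)<\varepsilon$ such that no entropy
solution of \eqref{SCL} on $[0,T]$ belongs to $L^\infty(0,T;\mathcal W_q)$ for
any $q<\infty$.
\end{theorem}

\begin{remark}
Theorem~\ref{T1} gives $V_p(u(t))^p\le V_p(u_0)^p+CV_p(u_0)^{p+2}$. It therefore
contains \cite[Theorem 1]{Glass}, where $p\le\frac32$ and the error is
$V_p(u_0)^{2p}$. Since $V_{p,\infty}\le V_p\le V_3$ for $p\ge3$,
Theorem~\ref{T3} shows that Theorems~\ref{T1} and \ref{T2} fail for every
$p\ge3$.
\end{remark}

\begin{remark}
Theorem~\ref{T2} covers all small data in $\mathcal W_p$, and the solution stays
in $\mathcal W_q$ for every $q>p$. We do not prove that it stays in
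$\mathcal W_p$ itself when \eqref{M} fails and $p>1$. We do not address
uniqueness.
\end{remark}

\noindent\textbf{Previous works.}
For $BV$ data, Glimm's theory was extended beyond genuine nonlinearity and
linear degeneracy by Liu \cite{Liu81} and by Bianchini and Bressan \cite{BB}.
If both fields are genuinely nonlinear, small $L^\infty$ data are allowed, by
Glimm and Lax \cite{GL} and Bianchini, Colombo and Monti \cite{BCM}; see
\cite{BMV,CFK} for recent uniqueness results in that class. This theory rests on
the decay of waves, which is not available for degenerate fields. In the
genuinely nonlinear case, Theorem~\ref{T1} is new only as a regularity result.

The $p$-variation was studied for scalar laws by Bourdarias, Gisclon and Junca
\cite{BGJ}. Haspot and Junca \cite{HJ} treated systems with one genuinely
nonlinear and one linearly degenerate field, for Riemann invariants small in
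$\mathcal W_3\times L^\infty$. Bourdarias, Choudhury, Guelmame and Junca
\cite{BCGJ} obtained a similar result for triangular systems, and an example of
blow-up for data outside $\mathcal W_3$. These two papers identified the role of
the exponent $3$, which comes from summing the cubes of shock strengths along a
characteristic. In both, one Riemann invariant evolves as for a scalar law.
Theorem~\ref{T3} shows that the exponent $3$ itself is not admissible in
general. To our knowledge, \cite{Glass} is the only earlier result of this type
for fully coupled systems with degenerate fields.

\medskip\noindent\textbf{Ideas of proof.}
We regard $w_2$ as the solution of a scalar law whose source is the divergence
of a flux, namely the cubic jumps of $w_2$ across $1$-shocks. We bound the
$p$-variation of this flux along all families of curves transversal to the first
field. No Glimm functional is used, nor the Love--Young inequality, which would
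require $p<2$.

The source cannot be bounded in total variation. If a shock of size $\sigma$
absorbs, one by one, $(\sigma/a)^p$ jumps of its own family with size $a$ and
alternating signs, it emits in general as many waves of size about $\sigma^2a$.
Their sum is unbounded as $a\to0$ when $p>1$. (This seems to us incompatible
with \cite[Remark 2]{Glass}; no result of that paper is used below.) However, if
$X$ bounds the $p$-variation, there are about $(X/b)^p$ shocks of size $b$, and
they absorb disjoint parts of the solution. By H\"older's inequality, what they
emit has $p$-variation of order $X^pb^{3-p}$. This is summable over dyadic
$b\le X$ when $p<3$.

Without \eqref{M}, shocks may split and recombine. We then show that the flux
can decrease appreciably only through cancellations, which we count, or through
changes of the local state. Since the flux is bounded, this one-sided estimate
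suffices for the weak $p$-variation.

We borrow the convex envelope construction of wave curves from \cite{BB}, and
the labelling of waves from Liu's wave tracing \cite{Liu77} and its pointwise
form \cite{BM}. The functional $\Psi$ in Lemma~\ref{L:click} is an upward
truncated variation, as in \cite{Loch}.

\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{S2} collects facts on variations and on the Riemann problem.
Section~\ref{S3} introduces the scheme and the tools of the proof.
Theorems~\ref{T1} and \ref{T2} are proved in Section~\ref{S4}, and
Theorem~\ref{T3} in Section~\ref{S5}. Two technical proofs are given in the
Appendix.

\medskip\noindent\textbf{General notation.}
Except in Section~\ref{S5}, $p\in[1,3)$ is fixed and constants $C$ depend only
on $f$, $\overline u$ and $p$. The letter $V$ stands for $V_p$ or
$V_{p,\infty}$. Sums over $b$ run over integer powers of $2$.

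\section{Preliminary material}\label{S2}

\subsection{Functions of bounded $p$-variation}

Any $K$ non-overlapping intervals $[x_k,x_k']$ are part of a subdivision with at
most $2K$ steps. Hence
\begin{equation}\label{Ksum}
\sum_{k=1}^K|v(x_k')-v(x_k)|\le2K^{1-\frac1p}\,V(v).
\end{equation}
The $K$-th largest of these increments is thus at most $2K^{-1/p}V(v)$. This
gives $V_q(v)\le C_qV(v)$ for $q>p$, in particular for $q=3$. Functions in
$\mathcal W_q$ are regulated, and a sequence bounded in $L^\infty$ and in $V_q$
has a pointwise convergent subsequence (Helly's principle \cite{MO}).

\begin{lemma}\label{L:color}
Consider finitely many intervals $I$ of a totally ordered discrete set, with
weights $\mu_I\ge0$. Assume that the intervals containing any given point have
total weight at most $A$. Then there are sets $S_I\subset[0,A]$ of measure
$\mu_I$ such that $S_I\cap S_{I'}=\emptyset$ whenever two distinct intervals
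$I,I'$ of the family meet.
\end{lemma}
\begin{proof}
Treat the intervals in the order of their left endpoints. The earlier intervals
that meet $I$ contain its left endpoint, so they occupy a measure at most
$A-\mu_I$.
\end{proof}

\subsection{Wave curves and the Riemann problem}

We take $w(\overline u)=0$ and $r_i=\partial u/\partial w_i$. After a linear
change of $(t,x)$, we may assume $-\frac12<\lambda_1<0<\lambda_2<\frac12$ near
$\overline u$. The reflection $x\mapsto-x$ exchanges the two families, so each
statement on the first family has a mirror image, which we use freely.

\begin{proposition}\label{P:wave}
To each small $w^-\in\R^2$ and small $\sigma$ of sign $\varsigma$ one can
associate Lipschitz functions $w,\kappa,s$ of $y\in[0,|\sigma|]$, with
$w(0)=w^-$ and $w_1'=\varsigma$, having the following properties.
\begin{enumerate}
\item The function $\kappa$ is nonnegative, vanishes at both ends and satisfies
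$|\kappa''|\le C$. The speed $s$ is close to $\lambda_1(\overline u)$,
nondecreasing, and locally constant where $\kappa>0$.
\item There are smooth functions $c,G$, depending only on $f$ and $\varsigma$,
such that
\begin{equation}\label{ODE}
w_2'=e:=\kappa\,c(w,\kappa,\kappa'),\qquad \kappa''=G(w,\kappa,\kappa')-s'.
\end{equation}
\item Let $y(\xi)=\sup\{y:s(y)<\xi\}$, with $\sup\emptyset=0$. Then
$\kappa(y(\xi))=0$, and $w(y(x/t))$ defines an entropy solution.
\item The jump $E_1(w^-,\sigma)=\int e\,dy$ of $w_2$ is Lipschitz, with local
constant at most $C|\sigma|$.
\item Assume \eqref{M}. If $\sigma>0$ then $\kappa\equiv0$. If $\sigma<0$ then
$s$ is constant and $E_1=\sigma^3D(w^-,\sigma)$, with $D$ smooth.
\end{enumerate}
\end{proposition}

The proof is in Subsection~\ref{A1}. We call this object a \emph{$1$-wave} of
\emph{strength} $\sigma$ and \emph{size} $|\sigma|$, and we use the same words
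for its restriction between two zeros of $\kappa$. Every $1$-wave satisfies
$\kappa\le C\sigma^2$, $|\kappa'|\le C|\sigma|$ and $|E_1|\le C|\sigma|^3$.

Let $E_2(w^+,\sigma)$ be the jump of $w_1$ across the $2$-wave with right state
$w^+$ and with jump $\sigma$ in $w_2$. The Riemann problem $(w^-,w^+)$ reduces to
\begin{equation}\label{RP}
w_1^+-w_1^-=\sigma_1+E_2(w^+,\sigma_2),\qquad
w_2^+-w_2^-=\sigma_2+E_1(w^-,\sigma_1).
\end{equation}
For small states it is solved by contraction, with
$|\sigma_1|+|\sigma_2|\le C|w^+-w^-|$.

\section{Main ingredients}\label{S3}

\subsection{The random choice scheme}

Let $h>0$ and $I_j=((j-1)h,jh)$. Put $w^0_j=w(u_0(jh))$ for $|j|\le h^{-2}$, and
extend this sequence by constants on both sides. Given the step function $w^n$,
solve its Riemann problems during a time $h$, and let $w^{n+1}_j$ be the value of
the result at some point of $I_j$. These points are arbitrary until
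Subsection~\ref{S:end}.

The \emph{vertex} $z=(n,j)$, in row $n$ and column $j$, is the Riemann problem
$(w^n_j,w^n_{j+1})$. It has a left state $w(z)=w^n_j$, strengths $\sigma_i(z)$
and jumps $E_i(z)$. The new states cut its $1$-wave, at a zero of $\kappa$, into
two possibly trivial waves. The left one travels along a \emph{$1$-edge} to
$(n+1,j-1)$, and the right one along a $1$-edge to $(n+1,j)$. Similarly, two
\emph{$2$-edges} go from $z$ to $(n+1,j)$ and $(n+1,j+1)$. We write
$\sigma_i(\alpha)$, $E_i(\alpha)$ for the wave on an $i$-edge $\alpha$; both are
additive under cuts.

The waves entering $(n+1,j)$ connect $w^{n+1}_j$ to $w^{n+1}_{j+1}$ in the
following order: the $2$-wave from column $j-1$, the $1$-wave from column $j$,
the $2$-wave from column $j$, the $1$-wave from column $j+1$. We say that a
$1$-edge from $z$ to $z'$ \emph{crosses} the $2$-edges that precede it in this
list. These are the $2$-edges entering $z'$ from a vertex strictly to the left
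of $z$.

Define the \emph{source} $m_i(z)=\sigma_i(z)-\sum_{\alpha\to z}\sigma_i(\alpha)$,
where the sum is over incoming $i$-edges. Let $g_i(0,j)$ be the jump of $w^0_i$
at $(0,j)$, and $g_i=0$ on the other rows. By \eqref{RP},
\begin{equation}\label{source}
m_2(z)=g_2(z)-\Big(E_1(z)-\sum_{\alpha\to z}E_1(\alpha)\Big),
\end{equation}
and symmetrically. For a set $P$ of vertices, $m_i(P)$ and $g_i(P)$ denote sums
over $P$.

\subsection{Pasts and the main functional}

We fix a last row $N$ and consider only the vertices of rows $0,\dots,N$, with
their outgoing edges. Finitely many of them are nontrivial. Define
\[
(n,j)\le_1(n',j')\iff n\le n',\ j\ge j',\qquad
(n,j)\le_2(n',j')\iff n\le n',\ j\le j'.
\]
An \emph{$i$-past} is a set of vertices that is closed downwards for $\le_i$. A
path of $i$-edges leaves an $i$-past at most once and never returns. For an
$i$-past $P$, let $\mathcal E_i(P)$ be the sum of $E_i(\alpha)$ over the
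$i$-edges leaving $P$. For a function $\Phi$ of the $i$-pasts, let $\|\Phi\|$ be
the supremum of $V(k\mapsto\Phi(P_k))$ over all chains
$P_0\subset\dots\subset P_K$. We set
\[
X_1=\|m_1\|\ \text{ (on $2$-pasts)},\qquad
X_2=\|m_2\|\ \text{ (on $1$-pasts)},\qquad X=X_1+X_2.
\]
By \eqref{source}, $m_2(P)=g_2(P)-\mathcal E_1(P)$ for every $1$-past $P$. As
$P$ meets row $0$ in a half-line,
\begin{equation}\label{XE}
X_2\le V(w^0_2)+\|\mathcal E_1\|,\qquad\text{and likewise}\qquad
X_1\le V(w^0_1)+\|\mathcal E_2\|.
\end{equation}

\subsection{Random characteristics}

Fix $i$. Let each vertex $z$ choose, independently, one of its two outgoing
$i$-edges $\alpha$, with probability $\sigma_i(\alpha)/\sigma_i(z)$ (arbitrarily
if $\sigma_i(z)=0$). The chosen edges form the \emph{$i$-forest}. This
randomness is a tool of the analysis and is unrelated to the sampling in the
scheme. Let $T_z$ be the set of vertices whose path in the forest passes through
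$z$, including $z$. It depends only on the choices made in earlier rows. By
induction on the row, for $\alpha$ issued from $z$,
\begin{equation}\label{tree}
\sigma_i(z)=\Ex\,m_i(T_z),\qquad
\sigma_i(\alpha)=\Ex\big[\mathbf 1_{\alpha\text{ chosen}}\ m_i(T_z)\big].
\end{equation}

The $1$-forest defines a total order $\prec$. List row $N$ from left to right,
then recursively insert just before each vertex its children, from left to
right. Each $T_z$ is an interval ending at $z$. Paths do not cross, so
$(n,j)\prec(n,j+1)$. The parent of $(n,j)$ is in a column $\le j$, so
$(n,j)\prec(n+1,j)$. Thus the initial segments of $\prec$ are $2$-pasts, and the
partial sums of $m_1$ along $\prec$ have variation $V$ at most $X_1$. For the
$2$-forest we list from right to left, and the initial segments are $1$-pasts.

\begin{lemma}\label{L:cut}
Among the $i$-edges leaving an $i$-past, or among the vertices of a row, any $K$
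of the $i$-waves have total size at most $2XK^{1-1/p}$. In particular,
\begin{equation}\label{cut}
\sum|\sigma_i|^3\le CX^3,\qquad \sum_{|\sigma_i|>b}|\sigma_i|\le A_b:=CX^pb^{1-p}.
\end{equation}
Moreover $V(w^n_i)\le X_i+CX^3$ for every $n\le N$.
\end{lemma}
\begin{proof}
The origins of the chosen edges that leave an $i$-past have disjoint sets $T_z$,
and so do the vertices of a row. The first claim follows from \eqref{tree} and
\eqref{Ksum}, and implies \eqref{cut}. The sets $\bigcup_{j'\le j}T_{(n,j')}$ of
the $1$-forest form a chain of $2$-pasts. So by \eqref{tree} and convexity, the
partial sums of $\sigma_1(n,\cdot)$ have variation at most $X_1$. By \eqref{RP},
they differ from $w^n_1$ by a constant plus a function of total variation at
most $CX^3$.
\end{proof}

We also need a representation of $w_2$. In the $2$-forest, for $z=(n,j)$, let
\[
P_z=\{z':z'\preceq z\},\qquad R_z=\bigcup_{j'<j}T_{(n,j')}.
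\]
The set $R_z$ is the complement of $P_z$ in the rows $\le n$, and it lies in the
columns $<j$. Apart from $z$, the vertices of $P_z$ in the rows $\ge n$ lie in
the columns $>j$. We have
\[
w_2(z)=w^0_2(-\infty)+\Ex\,m_2(R_z)+\sum_{j'<j}E_1(n,j').
\]
The $1$-edges leaving $R_z$ are exactly those issued from its row $n$. Summing
\eqref{source} over $R_z$ therefore gives
\begin{equation}\label{rep}
w_2(z)=w^0_2(+\infty)+\Ex\Big[-g_2(P_z)
+\sum_{\alpha\text{ from }P_z\text{ to }R_z}E_1(\alpha)\Big].
\end{equation}

\subsection{Labels and persistence of shocks}

This subsection and the next are needed only for Theorem~\ref{T2}.

At each vertex $z$ we create an interval of \emph{labels}, of length $|m_1(z)|$
and with the sign of $m_1(z)$. A \emph{packet} is an ordered set of living
labels of one sign; its strength is its signed length. Three packets are present
at $z$: those of the two incoming $1$-edges and, to their right, the new one. We
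merge the first two, and then merge the result with the third. When two packets
of opposite signs merge, equal lengths are cancelled progressively, starting
from the junction. The surviving labels are identified, in order, with
$[0,|\sigma_1(z)|]$, and are shared between the outgoing edges according to the
cut. Cancelled labels keep their place in the list and are carried along, so the
order $\ell'<\ell$ of two labels never changes.

A label $\ell$ that is alive on a vertex or an edge receives the values
$w,\kappa,e$ of the wave at its position. For a $1$-past $P$, let
$\kappa_P(\ell)$ and $e_P(\ell)$ be the values on the edge by which $\ell$ leaves
$P$ alive, and $0$ if there is no such edge. Then
$\mathcal E_1(P)=\int e_P\,d\ell$.

The edges from $P_z$ to $R_z$ carry labels smaller than those alive at $z$. The
other edges leaving $P_z$, except those issued from $z$, carry larger ones. So
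\eqref{rep} gives, for $\ell$ alive at $z$,
\begin{equation}\label{rep2}
w_2(\ell,z)=w^0_2(+\infty)+\Ex\Big[-g_2(P_z)+\int_{\ell'<\ell}e_{P_z}\,d\ell'\Big].
\end{equation}
New labels are put on the right, and two labels that cancel each other lie on
the same side of any survivor. Hence, if $\ell$ travels along an edge from $z$
to $z'$ and survives,
\begin{equation}\label{rep1}
w_1(\ell,z')-w_1(\ell,z)=-\sum_{\alpha\text{ crossed}}E_2(\alpha).
\end{equation}

Measure positions in the packet of $\ell$ by length, with $\ell$ at $0$. An end
of this packet can move in three ways. It moves outwards when a packet of the
same sign merges. It moves inwards continuously by \emph{erosion}, when a packet
of the opposite sign merges; $\ell$ is cancelled if the end reaches $0$.
Finally, it jumps inwards when it is \emph{cut} at an interior zero of $\kappa$.

\begin{lemma}\label{L:pers}
Let $b$ be small. Follow a label $\ell$ from an edge of size at most $2b$, up to
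a later edge or to its cancellation. Let $\overline\kappa,\overline e$ be its
initial values and $\kappa,e$ its final ones (zero if it is cancelled). Assume
that:
\begin{itemize}
\item at each vertex passed, $w$ is within $\rho$ of its initial value at every
label that has stayed alive in the packet of $\ell$ since the start;
\item positions being truncated to $[-4b,4b]$, an end of the packet moves
inwards by at most $\delta$ over any period in which that end is not cut.
\end{itemize}
Then, for a fixed constant $C_0$ with $|c|\le C_0$,
\begin{equation}\label{pers}
|e-\overline e|\le C_0(\kappa-\overline\kappa)+C\big(b\min(\delta,b)+b^2\rho\big).
\end{equation}
\end{lemma}

The proof is in Subsection~\ref{A2}.

\subsection{Counting cancellations}

Fix $\tau>0$. We describe a counter for the left ends of negative packets. Three
more counters are defined symmetrically, for the other end and the other sign.

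Call a packet \emph{large} if its strength is $\le-2\tau$. A packet carries a
counter $\chi\in[0,2\tau)$ as long as it is large. The counter starts at $0$,
unless it is inherited according to the following rules.
\begin{itemize}
\item At a cut, the left piece inherits the counter.
\item At a merging where the left packet is large, the result inherits the
counter of that packet.
\item Suppose that only the right packet is large, and let $x$ be the strength
of the left one. If $x\le0$, the counter becomes $(\chi+x)_+$. If $x>0$, it
increases with the eroded length, and is reset to $0$ each time it reaches
$2\tau$. We call such a reset a \emph{click}.
\end{itemize}
For a label in the right packet of a merging, with large packets throughout, we
have $\chi_{\rm old}+x\le\chi_{\rm new}+2\tau\,\#\text{clicks}$ in all cases.
Hence, over a period in which the packet of a label stays large and its left end
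is not cut,
\begin{equation}\label{disp}
\text{inward displacement of the left end}\ \le\ 2\tau\,(1+\#\text{clicks}).
\end{equation}

\begin{lemma}\label{L:click}
The total number of clicks is at most $CX^p\tau^{-p}$.
\end{lemma}
\begin{proof}
\textbf{1.} For a finite real sequence $W$, let $\Psi(W)$ be the maximum of
$\sum(\text{sum of the block}-\tau)_+$ over the partitions of $W$ into
consecutive blocks. The function $\Psi$ is convex, and does not increase when two
consecutive terms are replaced by their sum. If one of these terms is $2\tau$
and their sum is $\le-\tau$, it decreases by at least $\tau$. Indeed, a term
$\le-\tau$ can be made a block on its own at no loss, because
$(x+x'-2\tau)_+\le(x-\tau)_++(x'-\tau)_+$. Splitting that block then gains
$\tau$.

\textbf{2.} Consider one of the four counters; by symmetry it concerns negative
packets. Represent a large packet of strength $\sigma$ by the two numbers
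$(\chi,\sigma-\chi)$, or $(\sigma-\chi,\chi)$ for right ends. Represent any other
packet by its strength. Call these numbers \emph{letters}. The whole evolution is
obtained by repeating the following operations, row after row:
\begin{itemize}
\item moving the letters along $1$-edges, preserving their order;
\item appending $m_1(z)$ as the last letter at each vertex $z$;
\item at a vertex, splitting a letter into two letters of the same sign
(possibly zero), or adding two adjacent letters.
\end{itemize}
Each click is the addition of a letter $2\tau$ to an adjacent one, with result
$\le-2\tau$.

\textbf{3.} Run this evolution backwards. We maintain a sequence $W$ made of the
current letters, in order, interleaved with the \emph{waiting} sources, those not
yet appended. To undo an addition, replace the letter by its two summands. To
undo an appending, leave the letter in place as a waiting source. To undo a
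splitting of $x$, note that $W$ is a convex combination of the two sequences
obtained by putting $x$ in the place of one piece and $0$ in the place of the
other. Keep the one with the larger $\Psi$, and delete the $0$. By Step~1, we end
with an enumeration $W$ of the sources such that
$\Psi(W)\ge\tau\,\#\text{clicks}$.

At all stages, a letter or waiting source located at $z$ precedes the other
waiting sources located at $z'\ge_2z$. This is unaffected by splittings and
additions. It holds after undoing the appendings of a row, since each source was
the last letter at its vertex. It is preserved when a letter goes back from
$(n+1,j')$ to $(n,j)$, since $j\ge j'$ and the waiting sources lie in the rows
$\ge n+1$. So the initial segments of the final enumeration are $2$-pasts, and
\eqref{Ksum} gives
\[
\Psi(W)\le\sup_{K\ge0}\big(2XK^{1-1/p}-K\tau\big)\le CX^p\tau^{1-p}.\qedhere
\]
\end{proof}

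\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

\subsection{Structure of the proof and induction}

\begin{proposition}\label{P:main}
Let $V=V_{p,\infty}$, or let $V=V_p$ and assume \eqref{M}. If rows $0,\dots,N$
are defined and $X+\|w^0\|_\infty$ is small enough, independently of $N$, $h$ and
the sampling, then $\|\mathcal E_1\|+\|\mathcal E_2\|\le CX^3$.
\end{proposition}

Let us admit this for now, and put $\varepsilon=V(u_0)$. For $N=0$ we have
$X\le3\varepsilon$, by \eqref{RP}. Suppose that $X\le3\varepsilon$ for some $N$.
By Lemma~\ref{L:cut}, the states of row $N+1$ are within $C\varepsilon$ of
$w^0(-\infty)$, so its Riemann problems can be solved. Their strengths are
bounded by a constant times the incoming sizes, so \eqref{source} and
\eqref{cut} give $\sum_j|m_i(N+1,j)|\le C\varepsilon^3$. Hence
$X\le4\varepsilon$ for $N+1$. Proposition~\ref{P:main} and \eqref{XE} improve
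this to $X_i\le V(w^0_i)+C\varepsilon^3$, so that $X\le3\varepsilon$ again. The
scheme is therefore globally defined, and by Lemma~\ref{L:cut}
\begin{equation}\label{final}
V(w^n_i)\le V(w_i(u_0))+C\varepsilon^3\qquad\text{for all }n.
\end{equation}

By symmetry it suffices to bound $\|\mathcal E_1\|$. We use that
$V(w^0_2)\le CX$, that all waves have size at most $2X$, and that, since $p<3$,
\begin{equation}\label{dyadic}
\sum_{b\le2X}b^2A_b\le CX^3.
\end{equation}

\subsection{Monotone fields}

Here $V=V_p$. By Proposition~\ref{P:wave}, only the $1$-waves of negative
strength contribute to $\mathcal E_1$, and they are never cut. Call a vertex
\emph{negative} if $\sigma_1<0$. The $1$-forest follows the nontrivial outgoing
edge of such a vertex.

We partition the negative vertices into \emph{lines}. A line starts at a negative
vertex with no negative incoming $1$-edge. It follows the nontrivial edges, and
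stops before reaching a nonnegative vertex. When two lines reach the same
negative vertex, the one with the larger past maximal size continues (the left
one in case of a tie), and the other stops. Each line includes the edge issued
from its last vertex. Let $a_\gamma$ be the maximal size on the line $\gamma$.
Let $E_\gamma$ be the sequence of the values of $E_1$ along $\gamma$, preceded
and followed by $0$. Then
\[
\|\mathcal E_1\|\le Y:=\sum_\gamma V_p(E_\gamma)<\infty.
\]

We shall twice mark a set of $M$ vertices. For a marked $z$, let $B_z$ be the set
of vertices whose path in the $1$-forest first meets the marked set at $z$. It is
obtained from $T_z$ by removing the intervals $T_{z'}$, for the marked $z'$ whose
next marked vertex is $z$. Thus the sets $B_z$ are disjoint and consist of at
most $2M$ intervals in all. Note also that the path issued from $z'$ is
independent of $T_{z'}$.

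\medskip\noindent\textbf{1. Number of lines.}
Let $n_b$ be the number of lines with $a_\gamma>b$. Mark the first vertex of size
$>b$ on each of them. By the rule at mergings, no path of negative vertices joins
two of these. For each of them, mark also the first nonnegative vertex on its
path, if there is one. For $z$ of the first kind, \eqref{tree} gives
\[
-b>\sigma_1(z)=\Ex\,m_1(B_z)+\sum_{z'}\pi(z',z)\,\sigma_1(z'),
\]
where $\pi(z',z)$ is the probability that $z$ is the next marked vertex after
$z'$. It vanishes unless $z'$ is of the second kind, so the last sum is
nonnegative. Summing over $z$, H\"older's inequality gives
$b\,n_b\le X(4n_b)^{1-1/p}$. Hence
\begin{equation}\label{nb}
n_b\le CX^pb^{-p},\qquad\sum_\gamma a_\gamma^3\le CX^3.
\end{equation}

\noindent\textbf{2. Strengths along the lines.}
Now mark the last vertices $z_\gamma$ of the lines with $b<a_\gamma\le2b$. For
$z$ on such a line $\gamma$,
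\[
\sigma_1(z)=\Ex\,m_1(T_z\cap B_{z_\gamma})
+\sum_{\gamma'\ne\gamma}\pi_{\gamma'}(z)\,\sigma_1(z_{\gamma'}),
\]
where $\pi_{\gamma'}(z)$ is the probability that the path from $z_{\gamma'}$
passes through $z$ and that its next marked vertex is $z_\gamma$. This
probability is nondecreasing along $\gamma$, and
$\sum_\gamma\pi_{\gamma'}(z_\gamma)\le1$. So the total variations of the last sum
add up, over all $\gamma$, to at most $2b\,n_b$.

The intervals $T_z$ increase along $\gamma$. For an interval $I$ of
$B_{z_\gamma}$, the $p$-variation of $z\mapsto m_1(T_z\cap I)$ is thus at most
twice that of the partial sums of $m_1$ on $I$. There are at most $2n_b$ such
intervals, all disjoint. By H\"older's inequality,
\begin{equation}\label{strengths}
\sum_{b<a_\gamma\le2b}V_p(\sigma_1|_\gamma)\le2X(2n_b)^{1-1/p}+2b\,n_b\le CA_b.
\end{equation}

\noindent\textbf{3. States along a line.}
From one vertex of $\gamma$ to the next, $w_1(z)$ decreases by the strength of
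the $1$-edge entering on the left, if there is one, and by the jumps $E_2$ of the
crossed edges. The crossed edges all leave the $2$-past formed by the vertices
strictly to the left of $\gamma$ (extended vertically at both ends). By
\eqref{cut} they contribute a total variation at most $CX^3$. By \eqref{tree},
the cumulated strength entering on the left up to $z$ is the expectation of
$m_1$ over the part of $T_z$ that precedes $T_{z_0}$, where $z_0$ is the first
vertex of $\gamma$. Its $p$-variation is at most $X$.

For $w_2$ we use \eqref{rep}. Two lines never exchange their order. Let
$\mathcal L$ be the set of lines that are to the left of $\gamma$ in a common
row, or whose vertices all lie in rows before the first row of $\gamma$. Let
$z\in\gamma$. By the description of $P_z$ and $R_z$, an edge of a line $\gamma'$
that leaves $P_z$ ends in $R_z$ if and only if $\gamma'\in\mathcal L$. The set
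$\mathcal L$ does not depend on $z$, and $P_z$ increases along $\gamma$. Hence
$V_p(w_2|_\gamma)\le V_p(w^0_2)+Y$. In all,
\begin{equation}\label{states}
V_p(w|_\gamma)\le C(X+Y).
\end{equation}

\noindent\textbf{4. Conclusion.}
Since $E_1=\sigma_1^3D(w,\sigma_1)$ on a line,
\[
V_p(E_\gamma)\le Ca_\gamma^2\,V_p(\sigma_1|_\gamma)
+Ca_\gamma^3\big(1+V_p(w|_\gamma)\big).
\]
Summing with \eqref{dyadic}--\eqref{states} gives $Y\le CX^3(1+Y)$. For small $X$
this yields $Y\le CX^3$.\qed

\subsection{Arbitrary fields}

Here $V=V_{p,\infty}$. Regard $P\mapsto e_P$ as a function with values in
$L^1(d\ell)$, and let $Y<\infty$ be its norm $\|\cdot\|$. Then
$\|\mathcal E_1\|\le Y$. Fix a chain of $1$-pasts $P_0\subset\dots\subset P_K$.

\medskip\noindent\textbf{1. Phases.}
Follow a label from the edge by which it leaves $P_{k-1}$ alive, until it is on
an edge leaving $P_k$ or is cancelled. We divide this history into phases. The
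\emph{phase $(k,b)$} starts at the first edge of size $\le2b$, provided that this
size is $>b$. It ends at the first edge of size $\le b$, or at the end of the
history. Every edge that the label traverses during this phase has size $>b$.
Let $\Lambda_{k,b}$ be the set of labels having a phase $(k,b)$. They leave
$P_{k-1}$ on edges of size $>b$, so $|\Lambda_{k,b}|\le A_b$.

Apply Lemma~\ref{L:pers} to each phase, with the best constants $\delta$ and
$\rho$. For the labels that do not leave $P_{k-1}$ alive, use
$|e|\le C_0\kappa$. The terms in $\kappa$ telescope, and
$\int\kappa_{P_K}\le CX^3$ by \eqref{cut}. Therefore
\begin{equation}\label{sum}
\sum_{k=1}^K\|e_{P_k}-e_{P_{k-1}}\|_{L^1}\le CX^3
+C\sum_b\sum_{k=1}^K\int_{\Lambda_{k,b}}\big(b\min(\delta,b)+b^2\rho\big)\,d\ell.
\end{equation}

\noindent\textbf{2. Erosion.}
Fix $b$ and take $\tau=\frac14bK^{-1/p}$. Say that a label \emph{sees} a click if,
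at that instant, it is in the packet concerned and within $4b$ of the eroded end.
A click is seen by a set of labels of measure at most $4b$.

Consider a phase, up to the first instant at which a truncated displacement
reaches $\min(\delta,b/4)$. Until then the packet has size at least
$b/2\ge2\tau$, because it enters each vertex with size $>b$. We may shorten the
period of this displacement so that the end stays within $4b$ of the label. By
\eqref{disp},
\[
\min(\delta,b/4)\le2\tau\,(1+\#\text{clicks seen during the phase}).
\]
Lemma~\ref{L:click} now gives
\begin{equation}\label{erosion}
\sum_k\int_{\Lambda_{k,b}}\min(\delta,b)\,d\ell
\le C\tau KA_b+C\tau b\,X^p\tau^{-p}\le Cb\,A_bK^{1-1/p}.
\end{equation}

\noindent\textbf{3. Changes of state.}
We use the $2$-forest. The function $\Gamma(z)=(g_2(P_z),e_{P_z})\in\R\times L^1$
satisfies $V(\Gamma)\le C(X+Y)$ along $\prec$. To a phase we associate the
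interval $I=(z,z']$ of $\prec$, where $z$ is the origin of its first edge and
$z'$ is the last vertex at which the label is alive during the phase. By
\eqref{rep2}, \eqref{rep1}, \eqref{tree} and Jensen's inequality,
$\rho\le\Ex\,\widehat\rho$, where
\[
\widehat\rho=\operatorname*{osc}_{[z,z']}\Gamma+C\sum_{\alpha}|m_2(T_{z_\alpha})|^3.
\]
The sum runs over the chosen $2$-edges $\alpha$ crossed between $z$ and $z'$, and
$z_\alpha$ is the origin of $\alpha$. If $\alpha$ is crossed by the edge from
$z_1$ to $z_2$, then $z_\alpha$ is a child of $z_2$ lying to the left of $z_1$,
so $T_{z_\alpha}\subset(z_1,z_2]$. These sets are thus disjoint subintervals of
$I$. By \eqref{Ksum}, any $n$ phases with disjoint intervals satisfy
\[
\sum\widehat\rho\le C(X+Y)\,n^{1-1/p}.
\]

For fixed $b$, group the phases according to their index $k$ and their path, and
give each group the measure of its labels as a weight. The total weight is at
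most $KA_b$. If the interval of a phase contains a vertex $z''$, then the label
leaves the $1$-past $\{z:z\prec z''\}$ during that phase, on an edge of size $>b$.
So the intervals containing $z''$ have total weight at most $A_b$. Apply
Lemma~\ref{L:color}, and let $n(r)$ be the number of sets $S_I$ containing $r$.
Then $\int n(r)\,dr\le KA_b$, and by concavity
\begin{equation}\label{rho}
\sum_k\int_{\Lambda_{k,b}}\widehat\rho\,d\ell
\le C(X+Y)\int_0^{A_b}n(r)^{1-1/p}\,dr\le C(X+Y)A_bK^{1-1/p},
\end{equation}
with the convention $0^0=0$. Taking expectations gives the same bound for $\rho$.

\medskip\noindent\textbf{4. Conclusion.}
Insert \eqref{erosion} and \eqref{rho} in \eqref{sum} and use \eqref{dyadic}.
Dividing by $K^{1-1/p}$ and taking the supremum over chains, we get
$Y\le CX^3(1+Y)$. Hence $Y\le CX^3$, and Proposition~\ref{P:main} is proved.\qed

\subsection{End of the proof}\label{S:end}

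\noindent\textbf{Consistency.}
We adapt Glimm's argument \cite{Glimm}, choosing the sampling points uniformly
and independently in all cells and at all steps. Let $u^h$ be the approximate
solution, which is exact on each strip $nh\le t<(n+1)h$. For a convex entropy
$\eta$ and $0\le\phi\in C^1_c(\R^2)$, it satisfies the entropy inequality on
$[0,T]$ up to the error
\[
\sum_{0<nh\le T}\ \sum_j\int_{I_j}\phi(nh,x)
\big[\eta(u^h(nh,x))-\eta(u^h(nh^-,x))\big]\,dx.
\]
For linear $\eta$ there is equality, for every $\phi$.

Let $o_{n,j}$ be the oscillation of $u^h(nh^-,\cdot)$ on $I_j$. By
Lemma~\ref{L:cut}, $\sum_jo_{n,j}\le C_\phi h^{1/p-1}$ over the cells that meet
the support of $\phi$. Replacing $\phi$ by a constant in each cell thus changes
the error by $O(h^{1/p})$. What remains is a martingale in $n$, whose terms in a
given row are conditionally independent. Its variance is at most
$C\,\Ex\sum h^2o_{n,j}^2=O(h^{1/p})$. By Doob's inequality and the
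Borel--Cantelli lemma, the error tends to $0$ almost surely along $h=2^{-k}$,
uniformly in $T$. We fix samplings for which this holds for countable dense
families of test functions and of convex entropy pairs, including the linear
ones.

\medskip\noindent\textbf{Compactness.}
In $L^1_{loc}$, $u^h(t)$ is within $O(h^{1/p})$ of a row of the scheme. The rows
form a relatively compact set, by \eqref{final} and Helly's principle. The
identity for linear $\eta$ shows that $t\mapsto u^h(t)$ is asymptotically
equicontinuous in the sense of distributions. So a subsequence converges in
$L^1_{loc}$ for every $t$, to a weak solution $u$ satisfying the entropy
inequalities. Since $u_0$ is regulated, $u(0)=u_0$. The variation is lower
semicontinuous under pointwise convergence, so \eqref{final} gives the first
estimate of each theorem.

\medskip\noindent\textbf{Time estimates.}
Take $q=p$ for Theorem~\ref{T1} and $q>p$ for Theorem~\ref{T2}, so that
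$V_q(u(t))\le C_q\varepsilon$. For any function $v$,
$\|v(\cdot+d)-v\|_{L^q}\le|d|^{1/q}V_q(v)$. If $\phi_d$ is a standard mollifier of
width $d$, it follows that
\[
\|u(t)-u(t)*\phi_d\|_{L^q}\le C_q\varepsilon d^{1/q},\qquad
\|f(u(t))*\phi_d'\|_{L^q}\le C_q\varepsilon d^{1/q-1}.
\]
By \eqref{SCL}, $\partial_t(u*\phi_d)=-f(u)*\phi_d'$. Choosing $d=|t-s|$ gives
$\|u(t)-u(s)\|_{L^q}\le C_q\varepsilon|t-s|^{1/q}$. This completes the proof of
Theorems~\ref{T1} and \ref{T2}.\qed

\section{Optimality of the range: proof of Theorem \ref{T3}}\label{S5}

The idea is to carry a lacunary profile through a region where its field is
linearly degenerate, and then let it enter a region where the field is
nonlinear. There its scales break one after another, and the other Riemann
invariant records the resulting dissipation. By scaling we may take $T=3$.
Constants $C$ are absolute in this section.

\subsection{The system}

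Let $\epsilon_1>0$ be small. For $n\ge2$ put $\epsilon_n'=\epsilon_{n-1}/2$ and
$\epsilon_n=(\epsilon_n')^n$. Choose a smooth function $a$ with
$0\le a(\theta)\le\theta_+$ that equals a constant $k_n>0$ on each interval
$[\epsilon_n,\epsilon_n']$. This is possible if $k_n$ decays fast enough.
Consider
\begin{equation}\label{ex}
\Big(v+a(\theta)\frac{v^2}2\Big)_t+v_x=0,\qquad
\Big(\theta+\frac{v^2}2+a(\theta)\frac{v^3}3\Big)_t+\Big(\frac{v^2}2\Big)_x=0.
\end{equation}
The conserved variables $u=(u_1,u_2)$ are coordinates on a small disc $\Omega$
around $0$. Smooth solutions satisfy $\theta_t=0$ and $(1+a(\theta)v)v_t+v_x=0$.
So the system is strictly hyperbolic, with Riemann coordinates $\theta,v$, and it
satisfies \eqref{M} because $a\ge0$.

The function $\theta^2-\theta=-u_2+\frac12u_1^2+u_2^2+O(|u|^3)$ is an entropy with
zero flux, and it is convex if $\Omega$ is small. Hence \emph{$\theta$ is
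nondecreasing in time} for every entropy solution.

\subsection{Oscillating dissipation for the Burgers equation}

\begin{lemma}\label{L:burgers}
There is $c_0\in(0,1)$ with the following property. For all $M\in\mathbb N$ and
$S>0$ there is a Lipschitz function $\beta$, supported in $[0,1]$ and with
$V_3(\beta)\le C$, such that the entropy solution of $v_s+(v^2/2)_y=0$,
$v(0)=\beta$ has a dissipation rate $F(s)=-\frac12\frac d{ds}\int v^2dy$ whose
averages over $M+1$ successive subintervals of $(0,S)$ are alternately
$\ge2c_0$ and $\le c_0$.
\end{lemma}
\begin{proof}
Let $b_j=r^{-j}$, with $r$ a large integer, and
$\beta(y)=\sum_{j=j_0}^{j_1}b_j\sin(2\pi y/b_j^3)$ on $[0,1]$. Its
$\frac13$-H\"older seminorm is at most $C$, so $V_3(\beta)\le C$. Put
$D(s)=\int_0^sF$, which is nondecreasing.

Fix $j\in[j_0,j_1]$, and let $\overline v$ be the solution whose initial value is
the sum of the terms of index $<j$. For a small absolute constant $c_1$, we have
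$|\overline v_y|\le Cb_{j-1}^{-2}$ up to the time $s_j'=c_1b_{j-1}^2$. Until then,
\begin{equation}\label{relent}
\frac12\|(v-\overline v)(s)\|_2^2+D(s)
=\frac14\sum_{i=j}^{j_1}b_i^2-\frac12\int_0^s\!\!\int\overline v_y\,(v-\overline v)^2.
\end{equation}
By Gronwall's lemma, $\|v-\overline v\|_2^2+D\le Cb_j^2$ on $[0,s_j']$.

Let $s_j=Lb_j^2$, where $L$ is large and $r$ is large in terms of $L$. The
primitives of $v$ and $\overline v$ differ by at most $Cb_j^4$ initially, hence
at all times by the Lax--Hopf formula. Oleinik's inequality gives
$(v-\overline v)_y\le2/s_j$ at time $s_j$. Together these imply
$|v-\overline v|^2\le Cb_j^4/s_j=Cb_j^2/L$ at that time. The supports are
uniformly bounded, so \eqref{relent} gives
\[
D(s_j)\ge\Big(\frac14-\frac CL-\frac{CL}{r^2}\Big)b_j^2\ge\frac{b_j^2}8.
\]
For $j<j_1$ we have $s_{j+1}'<s_j<s_j'$. The average of $F$ over $(s_{j+1}',s_j)$
is at least $(\frac18-Cr^{-2})/L\ge\frac1{10L}$. Its average over $(s_j,s_j')$ is
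at most $Cr^{-2}\le\frac1{20L}$. It remains to take $c_0=\frac1{20L}$, with $j_0$
and $j_1-j_0$ large.
\end{proof}

\subsection{One block}

Fix $n\geq2$, and write $\epsilon=\epsilon_n$, $k=k_n$. Take $\beta$ from
Lemma~\ref{L:burgers} with $S=k\epsilon$ and $M\ge(c_0k\epsilon^3)^{-n}$. A
\emph{block of order $n$} is the following initial state on $(-4,1)$:
\[
v_0(x)=\epsilon\beta(-x),\qquad\theta_0=\epsilon\,\mathbf 1_{(0,1)}.
\]
We claim that any entropy solution whose initial value contains such a block
satisfies
\begin{equation}\label{block}
V_q\big(\theta(3,\cdot)|_{(-1,1)}\big)^q\ge\epsilon_n\qquad\text{for }1\le q\le n.
\end{equation}

\noindent\textbf{The degenerate region.}
Let $\overline v=\epsilon\beta(t-x)$, which is Lipschitz. From \eqref{ex},
\[
\Big(u_2-\overline vu_1+\frac{\overline v^2}2\Big)_t
+\Big(\frac{(v-\overline v)^2}2\Big)_x=\overline v_x\,a(\theta)\frac{v^2}2.
\]
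Since $0\le a(\theta)\le\theta$, the density on the left is at least
$\frac12\theta+\frac12(v-\overline v)^2$. It thus dominates the flux, which is
nonnegative, and it controls the right-hand side. It vanishes initially on
$(-4,0)$. By Gronwall's lemma, $v=\overline v$ and $\theta=0$ in $\{t-4<x<0\}$.

\medskip\noindent\textbf{The nonlinear region.}
If $\theta(3,\cdot)>\epsilon_n'$ on a subset of $(0,1)$ of positive measure, then
\eqref{block} holds, because $\theta(3,\cdot)=0$ on $(-1,0)$. Otherwise,
monotonicity in time gives $a(\theta)=k$ in $(0,3)\times(0,1)$. Extend the
solution there to $t<0$ by its constant initial value. In the variables $s=kx$,
$y=t-x$, the system becomes
\[
v_s+(v^2/2)_y=0,\qquad(v^2/2)_s+(v^3/3)_y=-\theta_t/k\le0.
\]
A bounded weak solution of the Burgers equation that satisfies this single
entropy inequality in an open set is a Kruzhkov solution there \cite{DOW}.

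By \eqref{ex}, $v$ and $v^2$ are weakly continuous in $x$ across $x=0$. So
$v(\cdot,x)\to\epsilon\beta$ strongly as $x\to0^+$. All speeds are positive, so
Kruzhkov's local uniqueness theorem shows that, for $t<3$, $v$ is the entropy
solution with initial value $\epsilon\beta$. For each $x\in(0,1)$ it vanishes for
$t\le0$ and for $t$ near $3$. Integrating the second equation of \eqref{ex} in
time, and using the scaling of the Burgers equation, we find
\[
\theta(3,x)-\epsilon=-\frac12\frac d{dx}\int v^2\,dt=k\epsilon^3F(k\epsilon x).
\]
The left-hand side of \eqref{block} is then at least
$M(c_0k\epsilon^3)^q\ge1$. The claim is proved.

\subsection{Conclusion}

For each $n\ge n_0$, place $\lceil1/\epsilon_n\rceil$ blocks of order $n$ on
disjoint intervals, and let $u_0=0$ elsewhere. Then
$V_3(u_0)^3\le C\sum_{n\ge n_0}\epsilon_n^2$ and
$\|u_0\|_\infty\le C\epsilon_{n_0}$, which are small for large $n_0$. By
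\eqref{block}, each order $n\ge\max(q,n_0)$ contributes at least $1$ to
$V_q(\theta(3,\cdot))^q$. So this variation is infinite for every $q$. By
continuity in time and Helly's principle, no entropy solution belongs to
$L^\infty(0,3;\mathcal W_q)$.\qed

\section{Appendix}

\subsection{Construction of the waves: proof of Proposition \ref{P:wave}}\label{A1}

We solve
\begin{equation}\label{profile}
\big(f(u)-\varsigma\kappa\,r_1(u)\big)'=s\,u',\qquad u'=\varsigma r_1+w_2'r_2.
\end{equation}
Write $\partial_{w_i}r_1=a_ir_1+b_ir_2$. The two components of \eqref{profile} are
\[
w_2'=\kappa\,c_*,\qquad\kappa'=\lambda_1(w)+\kappa\,d_*-s,\qquad
c_*=\frac{b_1}{\lambda_2-s-\varsigma\kappa b_2},\quad
d_*=-\varsigma a_1-a_2\kappa c_*.
\]
Here $c_*,d_*$ are smooth functions of $(w,\kappa,s)$ for $s$ near
$\lambda_1(\overline u)$.

Given a continuous function $g$ on $[0,|\sigma|]$, close to
$\lambda_1(\overline u)$, let $\mathcal F$ be a primitive of $g$ and
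$\check{\mathcal F}$ its lower convex envelope. Set $s=\check{\mathcal F}'$ and
$\kappa=\mathcal F-\check{\mathcal F}$, solve the equation for $w$, and define
$\mathcal Tg=\lambda_1(w)+\kappa d_*$. The map $g\mapsto s$ is $1$-Lipschitz for
the uniform norm and does not increase Lipschitz constants (see
\cite{BB,BM}). Hence $\mathcal T$ is a contraction of ratio $O(|\sigma|)$, and it
preserves a fixed Lipschitz bound. Its fixed point solves \eqref{profile} and
satisfies item~1.

After rescaling the interval to $[0,1]$, the map $\mathcal T$ and its fixed point
are Lipschitz in $(w^-,|\sigma|)$, and $E_1$ is $\sigma^2$ times a Lipschitz
function. This is item~4. Since $\kappa$ is small, the equation for $\kappa'$ can
be solved for $s$ as a smooth function of $(w,\kappa,\kappa')$. Differentiating
that equation and using $\kappa s'=0$ gives \eqref{ODE}, with
$G(w,0,0)=\varsigma\,\partial_{w_1}\lambda_1$.

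We have $\kappa(y(\xi))=0$ because $s$ is locally constant where $\kappa>0$. Any
entropy satisfies $D^2\eta(r_1,r_2)=0$, since $D^2\eta\,Df$ is symmetric.
Multiplying \eqref{profile} by $D\eta$ therefore gives
\[
\big(\zeta(u)-\varsigma\kappa\,D\eta\,r_1\big)'-s\,\eta(u)'=-\kappa\,D^2\eta(r_1,r_1).
\]
Integration between $y(\xi_1)$ and $y(\xi_2)$ gives the entropy inequality for
the self-similar function, with equality for linear $\eta$. This is item~3.

Assume \eqref{M}. If $\sigma>0$, the nondecreasing function
$g(y)=\lambda_1(w_1^-+y,w_2^-)$ is the fixed point, and $\kappa\equiv0$. If
$\sigma<0$, then $G(w,0,0)\le0$, so $\kappa''\le C(\kappa+|\kappa'|)$. By the
strong maximum principle, either $\kappa>0$ in the interior, or $\kappa\equiv0$,
in which case $s'=G(w,0,0)\le0$. In both cases $s$ is constant, and the end
states satisfy the Rankine--Hugoniot condition. The formula for $E_1$ expresses
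the classical second order contact between the Hugoniot curve and the integral
curve of $r_1$ \cite[Section 8.2]{Daf}.\qed

\subsection{Persistence of shocks: proof of Lemma \ref{L:pers}}\label{A2}

If $\delta\ge b$, then \eqref{pers} follows from $|e|\le C_0\kappa$ and
$\overline\kappa\le Cb^2$. So let $\delta<b$. We now regard $\overline\kappa$ as a
function on the initial packet, and $\kappa$ as a function on the packet of the
current vertex. At each instant, let $J\subset[-2b,2b]$ be the interval of
positions that have belonged to the packet since the start. It shrinks with time
and carries the original labels, so $|w-\overline w|\le\rho$ on $J$ at each vertex.

Put $\varphi=\overline\kappa-\kappa$, and let $H$ be the maximum of $\varphi_+$
over $J$ and over all the vertices passed. Define
\[
\psi(y)=C_1(\rho+H)(4b^2-y^2),
\]
with $C_1$ a large constant. At each instant, let $\mu$ be the maximum of
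$(\overline\kappa-\psi)_+$ over all the points that have been ends of $J$ so far.

\medskip\noindent\textbf{1. At each vertex, $\varphi\le\psi+\mu$ on $J$.}
This holds at the ends of $J$. Suppose that $\varphi-\psi$ has an interior maximum
larger than $\mu$. Then $H>0$, and at that point $\overline\kappa>0$ and
$\varphi'=\psi'$. By \eqref{ODE}, almost everywhere nearby,
\[
(\varphi-\psi)''\ge2C_1(\rho+H)-C\big(\rho+H+|\varphi'|\big)
\ge(2C_1-C-5CC_1b)(\rho+H)>0
\]
for $C_1$ large and $b$ small. This is a contradiction.

\medskip\noindent\textbf{2. At all instants, $\mu\le Cb\delta$.}
A cut inside $J$ takes place at a zero of $\kappa$, so by Step~1 it does not
increase $\mu$. Suppose that the left end of $J$ is being eroded, at a position
$y_1$. Let $y_0$ be the position of the left end of the packet after its last
cut, or at the start if it has not been cut. By assumption
$y_0\in[y_1-\delta,y_1]$.

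If there has been no cut, then $\overline\kappa(y_0)=0$, so
$\overline\kappa\le Cb\delta$ on $J\cap[y_1,y_1+\delta]$. Otherwise $y_0$ was an
interior zero of the function $\kappa$ of an earlier vertex. That function
satisfies $\kappa'(y_0)=0$, so it is at most $C\delta^2$ on
$J\cap[y_1,y_1+\delta]$. Step~1 at that vertex gives
$\overline\kappa-\psi\le\mu+C\delta^2$ on this set.

Thus the next stretch of length $\delta$ covered by this end raises $\mu$ at most
to $\max(Cb\delta,\mu+C\delta^2)$. The same holds on the right. There are at most
$2+2b/\delta$ such stretches, and the claim follows. (If $\delta=0$, then $J$ is
never eroded.)

\medskip\noindent\textbf{3. The estimate on $\kappa$.}
Steps~1 and 2 give $H\le4C_1b^2(\rho+H)+Cb\delta$. For small $b$ we deduce
\[
\psi+\mu\le\mathcal M:=C(b\delta+b^2\rho).
\]
So $\varphi\le\mathcal M$ on $J$, and $\overline\kappa\le\mathcal M$ at the ends of
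$J$. If $\ell$ is cancelled, then $0$ becomes an end of $J$. Hence
$\overline\kappa(0)\le\mathcal M$, which gives \eqref{pers}.

\medskip\noindent\textbf{4. The estimate on $e$.}
Otherwise consider the last vertex, and let
$\nu=\min(\overline\kappa(0),\kappa(0))\le Cb^2$. By \eqref{ODE},
\[
|e-\overline e|\le C|\varphi(0)|+C\nu\rho+C\nu|\varphi'(0)|.
\]
The slopes of $\kappa$ and $\overline\kappa$ are at most $\frac12$. If an end of
$J$ lies in $[-\nu,\nu]$, then $\nu\le\mathcal M+\nu/2$, so
$\nu|\varphi'(0)|\le C\mathcal M$. If not, both functions are positive on
$[-\nu,\nu]$. There \eqref{ODE} and Gronwall's lemma give
$|\varphi''|\le C(\rho+|\varphi(0)|+|\varphi'(0)|)$. Since
$\varphi(\pm\nu)\le\mathcal M$, Taylor's formula yields
$\nu|\varphi'(0)|\le C(\mathcal M+|\varphi(0)|)$.

In both cases $|e-\overline e|\le C(|\varphi(0)|+\mathcal M)$. Finally,
$\varphi(0)\le\mathcal M$ implies $|\varphi(0)|\le2\mathcal M-\varphi(0)$. This
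gives \eqref{pers} for any fixed, large enough $C_0$.\qed

\end{document}
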